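\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ind}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bV}{\mathbf V}
\newcommand{\hc}{\mathbf h_c}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\gb}{\beta}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tf}{\textsc{f}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

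\begin{document}

\title[The exact critical point shift at marginality]{The exact critical point shift\\ for pinning models with marginal disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the return exponent of a pinning model is $1/2$, disorder is marginal in the sense of the Harris criterion. Giacomin, Lacoin and Toninelli proved that it nevertheless shifts the critical point, and Berger and Lacoin found the leading order of the logarithm of the shift at weak disorder. Here we determine the shift itself, up to a factor $1+o(1)$: it is an explicit scale times a universal constant. This holds for every marginally relevant renewal, with an arbitrary slowly varying correction, and for every disorder law with an exponential moment. The rescaled free energy has a universal limit too. For the simple random walk with Gaussian charges of variance $\gb^2$, the shift is asymptotic to a constant times $\exp(-\pi/(2\gb^2))$. For the hierarchical model of Derrida, Hakim and Vannimenus with Gaussian charges it is asymptotic to $\gb^{\log 2}\,2^{-1/\gb^2}$ times a positive periodic function of an explicit variable.
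\end{abstract}

\maketitle

\section{Introduction}

\subsection{Pinning on a disordered line}
Take a simple symmetric random walk $S$ on $\Z$, let $\tau=\{n\ge0: S_{2n}=0\}$, and give each contact $n\in\tau$ the Boltzmann weight
\[
z_n:=\exp(\gb\go_n-\lambda(\gb)+h),\qquad \gb\ge0,\ h\in\R .
\]
Throughout the paper the charges $\go_n$ are IID with law $\bbP$, and
\begin{equation}\label{eq:omega}
\bbE\go_1=0,\qquad \bbE\go_1^2=1,\qquad \lambda(\gb):=\log\bbE e^{\gb\go_1}<\infty\ \text{ for $|\gb|$ small}.
\end{equation}
We set $\eta_n:=e^{\gb\go_n-\lambda(\gb)}-1$ and $\sigma^2:=\bbE\eta_1^2$. As $\gb\to0$ we have $\sigma\sim\gb$ and $\bbE|\eta_1|^3=O(\sigma^3)$.

The walk has a positive density of contacts when $h$ exceeds a critical value $h_c(\gb)$. Averaging the weights over $\go$ gives a homogeneous model whose critical point is $0$, so $h_c(\gb)\ge0$ measures the shift caused by disorder. Since only $\tau$ enters the weights, it may be replaced by any renewal process with inter-arrival law $K(n)=L(n)n^{-1-\alpha}$, $L$ slowly varying. The simple random walk has $\alpha=1/2$. We refer to \cite{Book} for background.

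\subsection{The critical point shift: the state of the art}
For $\alpha<1/2$ there is no shift at small $\gb$ \cite{Ken,T08}. For $\alpha>1/2$ there always is one \cite{DGLT,AZ}. Its exact weak disorder asymptotics were found in \cite{BCPSZ} for $\alpha>1$, and by Caravenna, Toninelli and Torri \cite{CTT} for $\alpha\in(1/2,1)$.

For $\alpha=1/2$, physicists made opposite predictions \cite{FLNO,DHV}. Giacomin, Lacoin and Toninelli \cite{GLT10} settled the matter by proving $h_c(\gb)\ge\exp(-c/\gb^4)$ for Gaussian charges, both for constant $L$ and for the hierarchical model of \cite{DHV}. For the renewal model they then lowered the power $4$ to $2+\gep$ \cite{GLT11}. Berger and Lacoin \cite{BL} characterized the functions $L$ that produce a shift and obtained the asymptotics of $\log h_c(\gb)$; for the simple random walk, $\gb^2\log h_c(\gb)\to-\pi/2$. To our knowledge these are the best available bounds. They leave a factor $\exp(o(\gb^{-2}))$ undetermined.

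The method of \cite{CTT} rests on continuous point-to-point partition functions in the scaling limit, and these do not exist at marginality. What survives is a random measure. It was constructed by Wei and Yu \cite{WY}, for $h=0$ and for renewals given by random walks, following the construction of the critical stochastic heat flow \cite{CSZ23}. For the two-dimensional directed polymer, a closely related marginal model, the free energy has recently been determined up to a constant factor \cite{BCT,BN}; the existence of an exact prefactor is conjectured in \cite{BN}.

\subsection{The exact shift}
We find $h_c(\gb)$ up to a factor $1+o(1)$, for all marginally relevant renewals (Theorem~\ref{th:main}) and for the hierarchical model (Theorem~\ref{th:hier}). For the simple random walk with Gaussian charges the result is
\begin{equation}\label{eq:srwG}
h_c(\gb)\stackrel{\gb\searrow0}\sim 4\sqrt\pi\,e^{\gamma_E/2-\pi/4}\;\hc\;\exp\Big(-\frac{\pi}{2\gb^2}\Big),
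\end{equation}
where $\gamma_E$ is Euler's constant and $\hc\in(0,\infty)$ is the same number for all these renewals and all disorder laws.

The main point is that the fractional moment method loses nothing. Let $Y$ be the normalized partition function of one block, summed over both end-points. A coarse graining in the spirit of \cite{DGLT,T09,GLT10} gives delocalization if $\bbE Y^\gamma$ is small for some $\gamma>2/3$. The rare stretch strategy of \cite{BG,GT} shows conversely that delocalization forces $\bbE Y^\gamma$ to be bounded for $\gamma<2/3$. We observe that log-convexity in $h$ joins these two statements: an arbitrarily small decrease of $h$ turns a bounded moment of order below $2/3$ into a small moment of order above $2/3$. The critical point is therefore determined by the law of $Y$, with an accuracy that is uniform in $\gb$.

It remains to show that $Y$ has a universal limit in law and that the limiting critical point is neither $0$ nor $\infty$. For the limit we replace blocks one at a time, a Lindeberg scheme which we borrow from Tsai \cite{Tsai}; see also \cite{CSZ23}, and \cite{Clark} for polymers on diamond lattices. The third moment is expanded in stretches of collisions, as in \cite{CSZ19b,GQT}. For positivity we use a change of measure based on a sum of block variables, which is related to the coarse-grained proxy of \cite{BCT}.

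The two models and the results are presented in Sections~\ref{sec:H} and \ref{sec:nH}, and the proofs occupy Sections~\ref{sec:Hproof} and \ref{sec:nHproof}. Moment estimates are collected in the appendix.

\section{The hierarchical model}\label{sec:H}

Fix the marginal value $B=\sqrt2$. Let $X_0=z_1$ and define the law of $X_n$ by
\begin{equation}\label{eq:rec}
X_{n+1}=\frac{X_nX_n'+B-1}{B},
\end{equation}
where $X_n'$ is an independent copy of $X_n$. The sequence $2^{-n}\bbE\log(X_n/B)$ is non-decreasing. Its limit $\tf(\gb,h)\ge0$ is the free energy, and $h_c(\gb):=\inf\{h:\tf(\gb,h)>0\}$. For Gaussian charges and small $\gb$, it is known from \cite{GLT10} and \cite{GLTh} respectively that
\[
\exp(-c/\gb^4)\le h_c(\gb)\le\exp(-c'/\gb^2).
\]

\begin{theorem}\label{th:hier}
Set $r_\gb:=2/\sigma^2+\log(2/\sigma^2)$. There is a continuous function $\Pi:\R\to(0,\infty)$ of period $1$ such that, for every disorder law satisfying \eqref{eq:omega},
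\[
h_c(\gb)\stackrel{\gb\searrow0}\sim \Pi(r_\gb)\,2^{-r_\gb/2}.
\]
\end{theorem}

For Gaussian charges $\sigma^{-2}=\gb^{-2}-1/2+o(1)$, so $h_c(\gb)$ is of order $\gb^{\log2}\,2^{-1/\gb^2}$. We do not know whether $\Pi$ is constant.

\section{The non-hierarchical model}\label{sec:nH}

Let $\tau$ be a renewal process started at $0$, with law $\bP$ and inter-arrival law
\begin{equation}\label{eq:K}
K(n)=L(n)\,n^{-3/2}>0,\qquad \sum_{n\ge1}K(n)=1,\qquad L\text{ slowly varying}.
\end{equation}
The partition function and the free energy are
\[
Z_{n,\go}:=\bE\Big[\ind_{\{n\in\tau\}}\prod_{i\in\tau\cap[1,n]}z_i\Big],\qquad
\tf(\gb,h):=\lim_{n\to\infty}\frac1n\log Z_{n,\go}.
\]
The limit exists almost surely and in $L^1$. It is non-random, non-negative, convex and non-decreasing in $h$, and it vanishes for $h\le0$ \cite{Book}. Again $h_c(\gb):=\inf\{h:\tf(\gb,h)>0\}$. Put
\[
u(n):=\bP(n\in\tau),\qquad D(n):=\sum_{m=1}^nu(m)^2 .
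\]
Doney's theorem \cite[Th.~B]{Doney} states that
\begin{equation}\label{eq:doney}
\lim_{n\to\infty}n^2K(n)u(n)=\frac1{2\pi}.
\end{equation}

We quote the following for comparison only.

\begin{theorem}[Berger and Lacoin \cite{BL}]
Suppose that $\go_1$ has all exponential moments. Then $h_c(\gb)>0$ for every $\gb>0$ if and only if $D(\infty)=\infty$. If $L(n)\to C_K\in(0,\infty)$, then $\gb^2\log h_c(\gb)\to-2\pi^2C_K^2$ as $\gb\searrow0$.
\end{theorem}

From now on we assume $D(\infty)=\infty$, and we define the length
\begin{equation}\label{eq:N}
N=N_\gb:=\max\{n:\ \sigma^2D(n)\le1\},
\end{equation}
which diverges as $\gb\searrow0$. Our main result is the following.

\begin{theorem}\label{th:main}
There exist a constant $\hc\in(0,\infty)$ and a convex function $\bF:\R\to[0,\infty)$, vanishing exactly on $(-\infty,\hc]$, with the following property. For every $K$ satisfying \eqref{eq:K} and $D(\infty)=\infty$, and every disorder law satisfying \eqref{eq:omega},
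\begin{equation}\label{eq:main}
h_c(\gb)\stackrel{\gb\searrow0}\sim\frac{\hc}{N_\gb\,u(N_\gb)}\sim 2\pi\hc\,\frac{L(N_\gb)}{\sqrt{N_\gb}},
\end{equation}
and for every $\hat h\in\R$
\begin{equation}\label{eq:mainF}
\lim_{\gb\searrow0}N_\gb\,\tf\Big(\gb,\frac{\hat h}{N_\gb u(N_\gb)}\Big)=\bF(\hat h).
\end{equation}
\end{theorem}

\begin{remark}\rm
For the simple random walk, $u(n)\sim(\pi n)^{-1/2}$ and $\pi D(n)=\log n+4\log2+\gamma_E-\pi+o(1)$ \cite[Prop.~3.2]{CSZ19a}. Hence
\[
h_c(\gb)\sim4\sqrt\pi\,e^{(\gamma_E-\pi)/2}\,\hc\,\exp\big(-\pi/(2\sigma^2)\big),
\]
which gives \eqref{eq:srwG}. Since $\sigma^{-2}=\gb^{-2}-\gb^{-1}\bbE\go_1^3+O(1)$, skewed charges change \eqref{eq:srwG} by a factor of order $\exp(\pi\bbE\go_1^3/(2\gb))$. Terminating renewals, and so wetting models, are covered after the usual translation of $h$ \cite[Ch.~1]{Book}.
\end{remark}

\begin{remark}\rm
As in \cite{CTT}, the universal constant is characterized, through \eqref{eq:bF} below, but we have no closed formula for it. We do not address the way in which $\bF$ vanishes at $\hc$.
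\end{remark}

\section{The exact shift: the hierarchical case}\label{sec:Hproof}

\subsection{Preliminaries}
The tools of this subsection serve for both models.

\begin{lemma}\label{th:interp}
Given $\gamma_c,\theta\in(0,1)$, there exist $0<\gamma_1<\gamma_c<\gamma<1$ with the following property. If $Y(h)=\sum_jc_je^{jh}$ with random $c_j\ge0$, and $h=\theta h_1+(1-\theta)h_0$, then
\[
\bbE[Y(h)^\gamma]\le\big(\bbE[Y(h_1)^{\gamma_1}]\big)^{\theta\gamma/\gamma_1}\big(\bbE[Y(h_0)]\big)^{(1-\theta)\gamma}.
\]
\end{lemma}

\begin{proof}
Define $\gamma$ by $1/\gamma=\theta/\gamma_1+1-\theta$. Then $\gamma_c<\gamma<1$ if $\gamma_1$ is close enough to $\gamma_c$. Now use $Y(h)\le Y(h_1)^\theta Y(h_0)^{1-\theta}$ and H\"older's inequality.
\end{proof}

\begin{lemma}\label{th:lind}
Let $\bY_1,\dots,\bY_M,\bY_1',\dots,\bY_M'$ be independent random vectors, with $\bY_i$ and $\bY_i'$ having the same mean and covariance. Let $P$ be a polynomial that is affine in each of its $M$ vector arguments. Let $\Delta_i$ be the part of $P(\bY_1',\dots,\bY_{i-1}',\bY_i,\dots,\bY_M)$ that is linear in $\bY_i$, and let $\Delta_i'$ be the same with $\bY_i'$ in place of $\bY_i$. Then for $\varphi\in C_b^3(\R)$
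\[
\big|\bbE\varphi(P(\bY_1,\dots,\bY_M))-\bbE\varphi(P(\bY_1',\dots,\bY_M'))\big|\le\|\varphi'''\|_\infty\sum_{i=1}^M\bbE\big[|\Delta_i|^3+|\Delta_i'|^3\big].
\]
\end{lemma}

\begin{proof}
Replace the vectors one at a time. At step $i$, expand $\varphi$ to second order around the value that $P$ takes when its $i$-th argument is $0$. Given the other vectors, $\Delta_i$ and $\Delta_i'$ have the same first two moments, so only the remainders are left.
\end{proof}

Finally, let $Z\ge0$ with $\bbE Z\le1$, let $\Xi$ be any random variable and $x\in\R$. H\"older's inequality applied to $Z^{3/4}\le(Z\wedge1)^{1/4}(Z\vee1)^{3/4}$ gives the first of the bounds
\begin{equation}\label{eq:test}
\bbE Z^{3/4}\le2\,(\bbE[Z\wedge1])^{1/4},\qquad \bbE[Z\wedge1]\le\bbP(\Xi\ge x)+\bbE[Z;\,\Xi<x],
\end{equation}
and the second is immediate. We also use that, for $Y\in L^2$ and $R>0$,
\begin{equation}\label{eq:cov}
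\Cov(Y,Y\wedge R)\ge\Var(Y\wedge R).
\end{equation}
This holds because $(Y-R)_+$ and $Y\wedge R$ are both non-decreasing functions of $Y$.

\subsection{A two-sided fractional moment criterion}
Let $\cR_j\subset\{1,\dots,2^j\}$ be generation $j$ of a Galton--Watson tree in which an individual has two children with probability $1/B$ and none otherwise. The mean offspring is $2/B=B$. As noted in \cite{GLT10}, iterating \eqref{eq:rec} gives
\[
X_{n+j}=\bE\prod_{i\in\cR_j}X_n^{(i)},
\]
with IID copies $X_n^{(i)}$ of $X_n$. Let $x_n:=\bP(\cR_n=\emptyset)$, which increases to $B-1$, and put $Y_n:=X_n-x_n$. Then $Y_n$ has the form required in Lemma~\ref{th:interp}, and
\begin{equation}\label{eq:recY}
BY_{n+1}=Y_nY_n'+x_n(Y_n+Y_n').
\end{equation}
For $n\ge1$ we have $X_n\ge x_1>0$ and $\tf\ge2^{-n}\bbE\log(X_n/B)$. So there is a constant $C_0$ such that
\begin{equation}\label{eq:C0}
\bbP(X_n\ge C_0)\ge1/2\ \text{ for some } n\ge1\quad\Longrightarrow\quad\tf(\gb,h)>0 .
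\end{equation}

\begin{lemma}\label{th:Hcrit}
Let $\gamma_c:=\log2/\log(B/(B-1))$, which is smaller than $3/4$.
\begin{enumerate}
\item If $\gamma\in(\gamma_c,1)$ and $\bbE Y_n^\gamma<B^\gamma-2(B-1)^\gamma$ for some $n$, then $\tf(\gb,h)=0$.
\item For $\gamma\in(0,\gamma_c)$ there are $C,n_0$, depending only on $\gamma$, such that $\tf(\gb,h)=0$ implies $\bbE Y_n^\gamma\le C$ for all $n\ge n_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the argument of \cite{GLT10}. By \eqref{eq:recY}, $A_n:=\bbE Y_n^\gamma$ satisfies $B^\gamma A_{n+1}\le A_n^2+2(B-1)^\gamma A_n$. Hence $A_n\to0$, and Jensen's inequality gives $\tf=0$.

For (2), let $x\ge C_0$, suppose $p:=\bbP(Y_n>x)>0$, and choose $j$ with $1\le2^jp<2$. With probability at least $1-1/e$, one of the $2^j$ copies of $Y_n$ that build $Y_{n+j}$ exceeds $x$. In that case $Y_{n+j}\ge(x_n/B)^jx$ by \eqref{eq:recY}. So \eqref{eq:C0} forces $(x_n/B)^jx<C_0$, and therefore $p\le2(C_0/x)^{\gamma_n}$ with $\gamma_n:=\log2/\log(B/x_n)$. Since $\gamma_n\nearrow\gamma_c$, the claim follows.
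\end{proof}

\subsection{The scaling limit}
Write $r=r_\gb$, $m_n=\bbE X_n$ and $s_n^2=\Var X_n$. We have $m_{n+1}=f(m_n)$ with $f(x)=(x^2+B-1)/B$, and $f(1)=1$, $f'(1)=B$. By the classical linearization at a repelling fixed point,
\begin{equation}\label{eq:koenigs}
m_n\to\mathbf m(y)\qquad\text{whenever } n\to\infty\text{ and }hB^n\to y,
\end{equation}
where $\mathbf m(y)=1+y+O(y^2)$ is continuous and $\mathbf m(By)=f(\mathbf m(y))$. As $f$ attracts $(B-1,1)$ to $B-1$, we get $\mathbf m(y)\to B-1$ for $y\to-\infty$.

\begin{lemma}\label{th:Hmom}
Put $w_n=2/s_n^2$ and $y_n=hB^n$. There are $t_0,c_0,C>0$ such that, if $\gb$ is small, $h\ge0$, $n\le r-t_0$ and $y_n\le c_0$, then
\begin{gather*}
y_n\le m_n-1\le2y_n,\qquad s_n^2\le\frac C{r-n},\qquad \bbE X_n^3\le1.1,\\
|w_n+\log w_n-(r-n)|\le\frac C{r-n}+C(r-n)y_n .
\end{gather*}
\end{lemma}

\begin{proof}
The bounds on $m_n$ follow from $m_{n+1}-1=B(m_n-1)(1+(m_n-1)/2)$. Next, $s_{n+1}^2=m_n^2s_n^2+s_n^4/2$, that is
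\begin{equation}\label{eq:w}
w_{n+1}=\frac{w_n^2}{m_n^2w_n+1}.
\end{equation}
Let $\psi_n:=w_n+\log w_n+n-r$. Then $\psi_0=O(ry_0)$, and expanding \eqref{eq:w} gives $\psi_{n+1}-\psi_n=O(w_n^{-2}+w_ny_n)$ when $w_n\ge2$. Suppose $|\psi_i|\le(r-i)/2$ for all $i<n$. Then $w_i$ is comparable to $r-i$ for these $i$, and summing the increments gives the claimed bound on $|\psi_n|$. That bound is at most $(r-n)/2$ if $t_0$ is large and $c_0$ small. This closes the induction and also bounds $s_n^2$.

The third centered moment $\kappa_n$ obeys
\[
B^3\kappa_{n+1}=2m_n^3\kappa_n+6m_n^2s_n^4+6m_ns_n^2\kappa_n+\kappa_n^2 .
\]
Since $2/B^3<3/4$, the bound $|\kappa_n|\le1/20$ propagates if $t_0$ is large and $c_0$ small. Then $\bbE X_n^3=m_n^3+3m_ns_n^2+\kappa_n\le1.1$.
\end{proof}

For $\varrho\in\R$, call \emph{$\varrho$-sequence} a disorder law together with a sequence $\gb\searrow0$ and integers $n_\gb$ such that $r_\gb-n_\gb\to\varrho$.

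\begin{proposition}\label{th:Hlimit}
Let $h=\hat hB^{-r}$ with $\hat h\ge0$, and let $t\in\Z$. Along every $\varrho$-sequence, $X_{n_\gb+t}$ is bounded in $L^3$ and converges in law. The limit depends only on $t$, $\hat h$ and $\varrho$.
\end{proposition}

\begin{proof}
Lemma~\ref{th:Hmom} gives the $L^3$ bound for $t$ negative enough, and \eqref{eq:rec} extends it to every $t$. Take two $\varrho$-sequences and extract subsequences along which $X_{n_\gb+t}$ converges in law for all $t$. We must show that the two families of limits coincide.

Their means agree by \eqref{eq:koenigs}. The corresponding limits $\mathbf w_t,\mathbf w_t'$ of $w_{n_\gb+t}$ solve the same recursion \eqref{eq:w}, and $\mathbf w_t-\mathbf w_t'\to0$ as $t\to-\infty$ by Lemma~\ref{th:Hmom}. For $m\ge1$ the map $w\mapsto w^2/(m^2w+1)$ is $1$-Lipschitz on $(0,\infty)$. Hence $\mathbf w_t=\mathbf w_t'$ for all $t$, and the variances agree.

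The limit at level $t$ is a multi-affine polynomial in $2^j$ independent copies of the limit at level $t-j$. Apply Lemma~\ref{th:lind}, ordering these copies from left to right in the tree. Each $\Delta_i$ or $\Delta_i'$ equals $B^{-j}$ times the $i$-th variable times $j$ independent factors, one for each sibling subtree along the branch to the root. Each sibling subtree uses only one of the two families. So by Lemma~\ref{th:Hmom} the third moments are at most $C_tB^{-3j}(1.1)^j$. The total error is at most a constant times $(1.1/\sqrt2)^j$, which vanishes as $j\to\infty$.
\end{proof}

\subsection{The proof of Theorem~\ref{th:hier}}
\subsubsection{Existence of the limit}
Take two $\varrho$-sequences and suppose that $\limsup B^rh_c(\gb)>\hat h_1>\hat h>0$ along the first one. Apply Lemma~\ref{th:interp} to $Y_{n_\gb+t}$ at the three points $-B^{-r}<\hat hB^{-r}<\hat h_1B^{-r}$. By Lemma~\ref{th:Hcrit}(2) and \eqref{eq:koenigs} we get, for some $\gamma>\gamma_c$ and at $h=\hat hB^{-r}$,
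\[
\lim_{\gb\searrow0}\bbE Y_{n_\gb+t}^\gamma\le C\big(\mathbf m(-B^{t-\varrho})-(B-1)\big)^{(1-\theta)\gamma},
\]
with $C$ independent of $t$. The right-hand side vanishes as $t\to\infty$. By Proposition~\ref{th:Hlimit} the left-hand side is the same for the second sequence. So Lemma~\ref{th:Hcrit}(1) gives $\liminf B^rh_c(\gb)\ge\hat h$ along the second sequence.

Therefore $B^rh_c(\gb)$ has the same limit $\Pi(\varrho)\in[0,\infty]$ along all $\varrho$-sequences, and $\Pi$ has period $1$. Every value of $r_\gb$ modulo $1$ is attained by arbitrarily small $\gb$, so a diagonal argument shows that $\Pi$ is continuous. By compactness of $\R/\Z$, the theorem follows once we know that $0<\Pi(\varrho)<\infty$.

\subsubsection{The limit is finite}
Let $\hat h$ be large and let $n$ be the last index with $y_n\le c_0$, so that $r-n$ is large. By Lemma~\ref{th:Hmom}, $m_n\in[1+c_0/B,1+2c_0]$ and $s_n^2$ is small. A fixed number of further iterations brings the mean above $2C_0$ and keeps the variance small. Chebyshev's inequality and \eqref{eq:C0} give $\tf>0$.

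\subsubsection{The limit is positive}
First let $h=0$. The limiting variances are positive and obey $s^2\mapsto s^2+s^4/2$, so they diverge with $t$. Given $A$, we can thus fix $t$ and $R$ such that $s^2:=\Var(X_n\wedge R)\ge A$ for $n=n_\gb+t$ and small $\gb$. Let
\[
\Xi:=\sum_{i=1}^{2^j}\big(X_n^{(i)}\wedge R-\bbE[X_n\wedge R]\big),\qquad x:=\gep B^js^2/2 .
\]
Then $\Var\Xi=2^js^2$. Under the probability with density $\prod_{i\in\cR_j}X_n^{(i)}$, the mean of $\Xi$ is at least $|\cR_j|s^2$ by \eqref{eq:cov}, and its variance is at most $2^js^2+R^2|\cR_j|$. Since $Y_{n+j}\le\bE[\prod_{i\in\cR_j}X_n^{(i)};\cR_j\ne\emptyset]$, the second bound in \eqref{eq:test} and Chebyshev's inequality yield
\[
\bbE[Y_{n+j}\wedge1]\le\bP(0<|\cR_j|<\gep B^j)+\frac{8}{\gep^2A}+\frac{4R^2}{\gep^2A^2B^j}.
\]
By the Kesten--Stigum theorem, $|\cR_j|/B^j$ converges almost surely to a limit that is positive on survival. Choosing $\gep$ small, then $A$ large, then $j$ large, we can make $\bbE Y_{n+j}^{3/4}$ as small as we wish, by \eqref{eq:test}.

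Raising $h$ to $\hat hB^{-r}$ increases $Y_{n+j}$ by a non-negative variable whose mean tends to $\mathbf m(\hat hB^{t+j-\varrho})-1$. So Lemma~\ref{th:Hcrit}(1) applies with $\gamma=3/4$ if $\hat h>0$ is small enough. \qed

\section{The exact shift: the non-hierarchical case}\label{sec:nHproof}

We use freely two facts about a positive sequence $f$ that varies regularly with index $a$ \cite[\S1.5]{BGT}. Potter's bounds say that, for every $\gep>0$,
\[
C_\gep^{-1}(n/m)^{a-\gep}\le f(n)/f(m)\le C_\gep(n/m)^{a+\gep}\qquad(1\le m\le n).
\]
Karamata's theorem says that $nf(n)/|a+1|$ is asymptotic to $\sum_{m\le n}f(m)$ if $a>-1$, and to $\sum_{m>n}f(m)$ if $a<-1$. Constants may depend on $K$.

For $1\le a\le b$, let
\[
Z_{a,b}:=\sum_{j\ge0}\ \sum_{a=t_0<\dots<t_j=b}z_{t_0}\prod_{i=1}^jK(t_i-t_{i-1})z_{t_i}.
\]
For an integer interval $\Lambda$ we define the block variable
\[
Y(\Lambda):=K(|\Lambda|)\sum_{a,b\in\Lambda,\ a\le b}Z_{a,b},\qquad Y_k:=Y(\{1,\dots,k\}).
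\]

\subsection{Finite-size criteria}

\begin{proposition}\label{th:crit}
The following statements hold with positive constants that do not depend on $k$, $\gb$, $h$ or the disorder law. We write $\tf=\tf(\gb,h)$.
\begin{enumerate}
\item For $\gamma\in(2/3,1)$: if $\bbE Y_k^\gamma\le c_\gamma$ for some $k$, then $\tf=0$.
\item For $\rho>3/2$ and $x>0$: if $p:=\bbP(Y_k>x)>0$, then $2k\tf\ge p\log(c_\rho\,x\,p^\rho)$.
\item For $\gep\in(0,1/3]$: $\ (1-2\gep)k\tf-C_\gep\le\bbE\log(1+Y_k)\le(k+\lceil\gep k\rceil)\tf+C_\gep$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Upper bounds on $\tf$.} For $\Lambda=(s,t]\cap\Z$ put
\[
\tilde Y(\Lambda):=\sum_{s<a\le b\le t}\sqrt{K(a-s)}\,Z_{a,b}\,\sqrt{K(t+1-b)},\qquad\tilde Y_k:=\tilde Y(\{1,\dots,k\}).
\]
Let $\Lambda_i=((i-1)k,ik]\cap\Z$. Consider a jump from $b\in\Lambda_i$ to $a\in\Lambda_j$ with $j>i$, and set $x=ik+1-b$ and $y=a-(j-1)k$. Then $a-b\ge\max(1,(j-i)/2)\,(x\vee y)$. So for any fixed $\nu\in(1,3/2)$, Potter's bounds give
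\[
K(a-b)\le C(j-i)^{-\nu}\sqrt{K(x)K(y)} .
\]
Decompose the trajectories according to the blocks they visit and to their first and last points in each of them. With $n=Mk+1$ we obtain
\begin{equation}\label{eq:cg}
Z_{n,\go}\le z_n\sum_{l\ge0}\ \sum_{0=i_0<\dots<i_{l+1}=M+1}\ \prod_{r=0}^l\frac{C}{(i_{r+1}-i_r)^{\nu}}\prod_{r=1}^l\tilde Y(\Lambda_{i_r}).
\end{equation}
The right-hand side is at most $Cz_n\prod_{i\le M}(1+C\tilde Y(\Lambda_i))$, and hence
\begin{equation}\label{eq:up1}
k\tf\le\bbE\log(1+C\tilde Y_k).
\end{equation}
Now choose $\nu$ with $\nu\gamma>1$ and apply $(\sum a_i)^\gamma\le\sum a_i^\gamma$ to \eqref{eq:cg}. We find that $\bbE Z_{n,\go}^\gamma$ is bounded in $M$, and so $\tf=0$, provided that
\begin{equation}\label{eq:up2}
C^\gamma\,\bbE[\tilde Y_k^\gamma]\sum_{i\ge1}i^{-\nu\gamma}\le\frac12 .
\end{equation}

To remove the singular weights in $\tilde Y$ we average over the ends of the block. Let $q=\lceil\gep k\rceil$. By Karamata's theorem,
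\[
\frac1{q^2}\sum_{s=0}^{q-1}\ \sum_{t=k-q+1}^k\tilde Y((s,t]\cap\Z)\le\frac1{q^2}\Big(\sum_{x=1}^k\sqrt{K(x)}\Big)^2\sum_{1\le a\le b\le k}Z_{a,b}\le C_\gep Y_k .
\]
By Jensen's inequality, for every concave increasing $\phi$ there is then a length $k'>(1-2\gep)k$ with $\bbE\phi(\tilde Y_{k'})\le\bbE\phi(C_\gep Y_k)$. Using \eqref{eq:up2} and \eqref{eq:up1} at length $k'$ gives (1) and the first inequality in (3).

\emph{Lower bounds on $\tf$.} We now leave gaps between the blocks: let $\Lambda_i'=(i(k+q)-k,\,i(k+q)]\cap\Z$, so that $0\in\Lambda_0'$. A jump from $\Lambda_i'$ to $\Lambda_j'$ has length between $q$ and $4(j-i)k$. Its weight is therefore at least $cK(k)(j-i)^{-\rho}$, with $c=c(\gep,\rho)$.

Let $i_1<i_2<\dots$ be the positive indices for which $Y(\Lambda_i')>x$, and $i_0=0$. The differences $i_r-i_{r-1}$ are IID geometric with mean $1/p$. Let $n$ be the first site of $\Lambda'_{i_m+1}$. Keeping only the trajectories that visit all these good blocks and no other site between $0$ and $n$, we get
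\[
Z_{n,\go}\ge cK(k)z_n\prod_{r=1}^mc\,(i_r-i_{r-1})^{-\rho}\,Y(\Lambda'_{i_r}).
\]
The law of large numbers and the bound $\bbE\log i_1\le\log(1/p)$ give
\[
(k+q)\tf\ge\bbE[\log(cY_k);\,Y_k>x]-\rho\,p\log(1/p).
\]
This yields (2). With $x=1$ it yields the second inequality in (3).
\end{proof}

\subsection{The scaling limit of a block}
Unless stated otherwise, from now on
\begin{equation}\label{eq:scale}
h=\frac{\hat h}{Nu(N)},\qquad\hat h\ge0\text{ fixed},\qquad\gb\searrow0 .
\end{equation}
We call a quantity \emph{universal} if it depends neither on $K$ nor on the disorder law. For bounded intervals $I,J\subset(0,\infty)$ let
\[
\cZ(I,J):=K(N)\sum_{a\le b:\ a/N\in I,\ b/N\in J}Z_{a,b}.
\]
Note that $Y_{\lfloor TN\rfloor}=(T^{-3/2}+o(1))\,\cZ((0,T],(0,T])$. The next statement is proved in the appendix.

\begin{proposition}\label{th:mom}
\begin{enumerate}
\item The means and covariances of the variables $\cZ(I,J)$ converge to universal limits.
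\item For every $T$ there is $C=C(T,\hat h)$ such that, for $s\ge0$ and $0<x,y\le\ell\le T$,
\[
\limsup_{\gb\searrow0}\big\|\cZ\big((s,s+x],(s+\ell-y,s+\ell]\big)\big\|_3\le C\,\frac{xy}{\sqrt\ell}\Big(\frac\ell{x\vee y}\Big)^{1/3}\Big(\frac{\ell^2}{xy}\Big)^{1/20}.
\]
\item Let $\mathbf e(T,\hat h)$ and $\mathbf s^2(T,\hat h)$ be the limits of the mean and of the variance of $Y_{\lfloor TN\rfloor}$. Then $\mathbf e(T,\hat h)\ge\hat h\sqrt T/4$. Moreover $\lim_{T\to\infty}\mathbf s^2(T,0)=\infty$, and $\lim_{T\to0}\mathbf s^2(T,A/\sqrt T)=0$ for every $A>0$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{th:limit}
For every $T>0$, the variable $Y_{\lfloor TN\rfloor}$ is bounded in $L^3$ and converges in law to a variable $\cY_T(\hat h)$ whose law is universal.
\end{proposition}

\begin{proof}
Let $W=\cZ((0,T],(0,T])$, which is bounded in $L^3$ by Proposition~\ref{th:mom}(2). Take two models, each with a sequence $\gb\searrow0$ along which $W$ converges in law. It suffices to show that the two limits $\mathcal W$ and $\mathcal W'$ have the same law.

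\emph{Step 1: discretization.} Cut $(0,T]$ into $M$ blocks of length $\ell=T/M$, and cut each block into cells of length $\delta<1$, with $\ell/\delta\in\N$. Let $\bY_i$ be the array of the variables $\cZ(I,J)$, where $I$ and $J$ are cells of block $i$. These arrays are independent. Define
\begin{equation}\label{eq:P}
P(\bY_1,\dots,\bY_M):=\sum_{l\ge1}\ \sum_{i_1<\dots<i_l}\ \sum_{I_r,J_r}\ \prod_{r=1}^l\bY_{i_r}(I_r,J_r)\prod_{r=1}^{l-1}(\sup I_{r+1}-\inf J_r)^{-3/2},
\end{equation}
where $I_r$ and $J_r$ run over the cells of block $i_r$.

This is the same sum over trajectories as $W$, except for the jumps between different blocks. If such a jump goes from $b\in NJ$ to $a\in NI$, its weight $K(a-b)$ is replaced by $K(N)(\sup I-\inf J)^{-3/2}$. The ratio of the new weight to the old one is always at most $1+o(1)$. It is at least $1-C\sqrt\delta-o(1)$ if $a-b\ge\sqrt\delta N$. Consider the trajectories that cross a block boundary with a shorter jump. With $v(n):=\bbE Z_{n,\go}$ and $v(0):=1$, their mean contribution to $W$ is at most
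\[
MK(N)\,e^{2h}\Big(\sum_{0\le n\le TN}v(n)\Big)^2\sum_{n\le\sqrt\delta N}nK(n)\le CM\delta^{1/4}
\]
for small $\gb$, by Lemma~\ref{th:mean} and \eqref{eq:doney}. Therefore
\begin{equation}\label{eq:disc}
\limsup_{\gb\searrow0}\bbE|W-P(\bY_1,\dots,\bY_M)|\le C_M\,\delta^{1/4}.
\end{equation}

\emph{Step 2: the contribution of one block.} Let block $i$ be $(s,s+\ell]$, and let $\Delta_i$ be the part of \eqref{eq:P} that is linear in $\bY_i$. For cells $I,J$ of this block, set $x_I=\sup I-s$ and $y_J=s+\ell-\inf J$. For a cell $J'\subset(0,s]$, set $d_{J'}=s-\inf J'$. Then
\[
(\sup I-\inf J')^{-3/2}\le(\ell/x_I)^{3/4}\phi(d_{J'}),\qquad\phi(d):=d^{-3/4}(d\vee\ell)^{-3/4},
\]
and a symmetric bound holds for the jump that leaves the block. Consequently $0\le\Delta_i\le Q_i^-Q_iQ_i^+$, where
\[
Q_i:=\sum_{I,J}\Big(\frac{\ell^2}{x_Iy_J}\Big)^{3/4}\bY_i(I,J),\qquad Q_i^-:=1+\sum_{J'}\phi(d_{J'})P_{<i}(J').
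\]
Here $P_{<i}(J')$ is the sum of the terms of \eqref{eq:P} with $J_l=J'$, and $Q_i^+$ is defined symmetrically from the blocks after $i$. The three factors depend on disjoint sets of blocks.

Group the cells according to the dyadic size of $x_I/\ell$ and $y_J/\ell$. Since $\ell/(x\vee y)\le(\ell^2/(xy))^{1/2}$ and $1-\frac16-\frac1{20}=\frac{47}{60}>\frac34$, Proposition~\ref{th:mom}(2) gives
\[
\limsup\|Q_i\|_3\le C\ell^{3/2}\sum_{j,j'\ge0}2^{(j+j')(3/4-47/60)}\le C\ell^{3/2}.
\]
By Step 1, the sum of $P_{<i}(J')$ over the cells with $d_{J'}\le d$ is at most $(1+o(1))\,\cZ((0,s],(s-d,s])$. Proposition~\ref{th:mom}(2) bounds the $L^3$ norm of the latter by $Cd^{19/20}$ in the limit. Hence
\[
\limsup\|Q_i^-\|_3\le1+C\sum_{d=2^{-j}s,\ j\ge0}\phi(d)\,d^{19/20}\le C\ell^{-11/20},
\]
and the same holds for $Q_i^+$. These constants do not depend on $i$, $M$ or $\delta$.

\emph{Step 3: replacement.} Along further subsequences, the arrays of the two models converge in law. By Proposition~\ref{th:mom}(1) and the $L^3$ bound, the two limits have the same means and covariances, so Lemma~\ref{th:lind} applies to them. In that lemma each of $Q_i^-$, $Q_i$, $Q_i^+$ is built from a single model. By Step 2, Fatou's lemma and independence, $\|\Delta_i\|_3$ and $\|\Delta_i'\|_3$ are at most $C\ell^{3/2-11/10}=C\ell^{2/5}$. Together with \eqref{eq:disc} this gives, for $\varphi\in C_b^3(\R)$,
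\[
|\bbE\varphi(\mathcal W)-\bbE\varphi(\mathcal W')|\le C_M\,\delta^{1/4}+CM\ell^{6/5},
\]
with constants that depend on $\varphi$. Let $\delta\to0$ and then $M\to\infty$.
\end{proof}

\subsection{Convergence of the free energy and of the critical point}
Use Proposition~\ref{th:crit}(3) with $k=\lfloor TN\rfloor$. By Proposition~\ref{th:limit},
\[
(1-2\gep)T\limsup_{\gb\searrow0}N\tf-C_\gep\le\bbE\log(1+\cY_T(\hat h))\le(1+\gep)T\liminf_{\gb\searrow0}N\tf+C_\gep .
\]
Divide by $T$, let $T\to\infty$ and then $\gep\to0$. This proves \eqref{eq:mainF} for $\hat h\ge0$, with the finite and universal limit
\begin{equation}\label{eq:bF}
\bF(\hat h)=\lim_{T\to\infty}\frac1T\,\bbE\log(1+\cY_T(\hat h)).\qquad\text{We set}\quad\hc:=\sup\{\hat h:\bF(\hat h)=0\}.
\end{equation}
For $\hat h\le0$, \eqref{eq:mainF} holds with $\bF(\hat h)=0$. The function $\bF$ is convex and non-decreasing, and $\hc\in[0,\infty]$. Clearly $\limsup Nu(N)h_c(\gb)\le\hc$.

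For the converse, let $0<\hat h<\hat h_1$ with $\bF(\hat h_1)=0$. At $\hat h_1$ we have $k\tf\to0$, so Proposition~\ref{th:crit}(2) gives
\begin{equation}\label{eq:tail}
\bbP(\cY_T(\hat h_1)>x)\le(c_\rho x)^{-1/\rho}\qquad\text{for all }T,x>0\text{ and }\rho>3/2 .
\end{equation}
Thus $\sup_T\bbE[\cY_T(\hat h_1)^{\gamma_1}]<\infty$ for every $\gamma_1<2/3$. At $h_0=-1/(Nu(N))$, summing over the number of contacts and using \eqref{eq:doney},
\[
\bbE Y_k\le kK(k)\sum_{j\ge1}e^{jh_0}\le\frac{kK(k)}{|h_0|}\longrightarrow\frac1{2\pi\sqrt T}.
\]
Lemma~\ref{th:interp}, with $\gamma_c=2/3$ and $\hat h=\theta\hat h_1-(1-\theta)$, now provides $\gamma>2/3$ such that
\[
\bbE[\cY_T(\hat h)^\gamma]\le C\,T^{-(1-\theta)\gamma/2}\qquad\text{for all }T .
\]
Fix $T$ so large that this is smaller than $c_\gamma$. Then Proposition~\ref{th:crit}(1) shows that $\tf(\gb,\hat h/(Nu(N)))=0$ for all small $\gb$. We conclude that $Nu(N)h_c(\gb)\to\hc$.

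\subsection{The constant is finite and positive}
This is all that remains of Theorem~\ref{th:main}.

\subsubsection{Finiteness}
By Proposition~\ref{th:mom}(3) and Chebyshev's inequality, for every $A>0$ there is a small $T$ with $\bbP(\cY_T(A/\sqrt T)>A/8)\ge1/2$. For large $A$ this is incompatible with \eqref{eq:tail}. Hence $\bF(A/\sqrt T)>0$ and $\hc<\infty$.

\subsubsection{Positivity}
By universality we may take Gaussian charges and $K(n)$ proportional to $n^{-3/2}$. First let $h=0$. Given $A\ge1$, Propositions~\ref{th:mom}(3) and \ref{th:limit} allow us to fix $T$ and $R$ such that
\[
s^2:=\Var(Y_\ell\wedge R)\ge A,\qquad\ell:=\lfloor TN\rfloor,
\]
for all small $\gb$. Let $\Lambda_i=((i-1)\ell,i\ell]\cap\Z$ and $k=M\ell$. In this subsection $\tau$ starts from a uniform point of $\{1,\dots,k\}$, the constants $c,c_0,C$ are absolute, and $o_M(1)$ vanishes as $M\to\infty$, uniformly in small $\gb$. Define
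\[
\bar Z:=\bE\prod_{n\in\tau\cap[1,2k]}z_n,\qquad\chi_i:=Y(\Lambda_i)\wedge R-\bbE[Y_\ell\wedge R],\qquad\Xi:=\sum_{i=1}^{2M}\chi_i .
\]
We have $\bbE\bar Z=1$ and $\Var\Xi=2Ms^2$. Also $Y_k\le C\bar Z$, because a jump longer than $2k$ has probability at least $ck^{-1/2}$.

Let $\bbP^\tau$ be the law of $\go$ shifted by $\gb$ on the sites of $\tau$, so that $\bbE[\bar Z;\Xi<x]=\bE\,\bbP^\tau(\Xi<x)$. Under $\bbP^\tau$ the $\chi_i$ are independent. Their means $g_i(\tau):=\bbE^\tau\chi_i$ lie in $[0,R]$, since $\chi_i$ is increasing in $\go$. Their variances equal $s^2$ for the blocks that $\tau$ misses, and are at most $R^2$ for the others.

The mean number of visited blocks among the first $2M$ is at most $C\sqrt M$. Indeed, the $\ell$ sites starting at the first contact in a block contain on average at least $c\sqrt\ell$ contacts, each site is counted in this way at most twice, and $[1,3k]$ contains on average at most $C\sqrt k$ contacts. Hence
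\begin{equation}\label{eq:varplant}
\bE\big[\Var_{\bbP^\tau}\Xi\big]\le2Ms^2+CR^2\sqrt M .
\end{equation}

We next bound $\sum_ig_i$ from below. Call a jump \emph{long} if it exceeds $\ell$; this has probability $p\in[c\ell^{-1/2},C\ell^{-1/2}]$. Distinct long jumps land in distinct blocks, each at the first contact in its block. Let $G_j$ be the value of $g_i$ for the block in which the $j$-th long jump lands. Let $\mathcal F_{j-1}$ be generated by the trajectory up to the departure point of that jump. Then $G_j$ is $\mathcal F_j$-measurable.

Given $\mathcal F_{j-1}$, each residue modulo $\ell$ of the landing point has probability at least $K(2\ell)/p\ge c/\ell$. If the residue is $a\in\{1,\dots,\ell\}$, the conditional mean of $G_j$ is
\[
\sum_{b=a}^\ell\Big(\sum_{n>\ell-b}K(n)\Big)\Cov(Z_{a,b},Y_\ell\wedge R).
\]
Each covariance is non-negative by the Harris inequality for increasing functions of independent variables, and each inner sum is at least $p$. So by \eqref{eq:cov},
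\[
\bE[G_j\mid\mathcal F_{j-1}]\ge\frac{cp}{\ell K(\ell)}\Cov(Y_\ell,Y_\ell\wedge R)\ge c_0s^2 .
\]
Let $\gep\in(0,1)$ and $J=\lceil\gep\sqrt M\rceil$. As $0\le G_j\le R$, Chebyshev's inequality for martingales shows that $\sum_{j\le J}G_j\ge c_0Js^2/2$ with probability $1-o_M(1)$.

The time $\Theta$ needed to complete one long jump satisfies, by Wald's identity,
\[
\bE[\Theta\wedge k]\le p^{-1}\sum_n(n\wedge k)K(n)\le Ck/\sqrt M .
\]
By Markov's inequality, the first $J$ long jumps all land in $[1,2k]$ with probability at least $1-CJ/\sqrt M$. Setting $x:=c_0\gep\sqrt Ms^2/4$, we have proved that
\[
\bP\Big(\sum_{i\le2M}g_i<2x\Big)\le C\gep+o_M(1).
\]
Combining this with \eqref{eq:test}, \eqref{eq:varplant} and Chebyshev's inequality,
\[
\bbE[\bar Z\wedge1]\le C\gep+o_M(1)+\frac{4Ms^2+CR^2\sqrt M}{x^2}\le C\gep+\frac C{\gep^2A}+o_M(1).
\]
Choose $\gep$ small, then $A$ large, then $M$ large. By \eqref{eq:test} we get $\bbE Y_k^{3/4}\le c_{3/4}/2$ for all small $\gb$, where $c_{3/4}$ is the constant of Proposition~\ref{th:crit}(1).

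Finally, raise $h$ from $0$ to $\hat h/(Nu(N))$, with $\hat h\le1$. By Lemma~\ref{th:mean}(1), $Y_k$ increases by a non-negative variable of mean at most $C_{M,T}\,\hat h$. So $\bbE Y_k^{3/4}\le c_{3/4}$ for some $\hat h>0$ and all small $\gb$. Proposition~\ref{th:crit}(1) gives $\hc\ge\hat h>0$, and the proof of Theorem~\ref{th:main} is complete. \qed

\appendix
\section{Moment estimates}

We prove Proposition~\ref{th:mom}. Recall that $v(n)=\bbE Z_{n,\go}$ and $v(0)=1$. Let $\vartheta(n):=nu(n)^2$, which is slowly varying. Writing $z_n=e^h(1+\eta_n)$ and expanding the product gives
\begin{equation}\label{eq:chaos}
e^{-h}Z_{a,b}=v(b-a)+\sum_{j\ge1}\ \sum_{a\le n_1<\dots<n_j\le b}v(n_1-a)\,\eta_{n_1}v(n_2-n_1)\cdots\eta_{n_j}v(b-n_j).
\end{equation}

\subsection{The first moment}

\begin{lemma}\label{th:mean}
\begin{enumerate}
\item For every $A$ there is $C_A$ such that $0\le hku(k)\le A$ implies
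\[
u(n)\le v(n)\le\big(1+C_Ahnu(n)\big)u(n)\quad(1\le n\le k),\qquad\sum_{n=1}^kv(n)^2\le D(k)+C_A\vartheta(k).
\]
\item Under \eqref{eq:scale}, if $n/N\to t>0$ then
\[
\frac{v(n)}{u(N)}\to\mathbf v(t):=\sum_{j\ge1}\frac{\hat h^{j-1}\pi^{j/2}}{\Gamma(j/2)}\,t^{j/2-1}=\frac1{\sqrt t}+\pi\hat h+\cdots .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $v(n)=e^h\sum_{j\ge1}(e^h-1)^{j-1}u_j(n)$, where $u_j(n)$ is the sum of $u(m_1)\cdots u(m_j)$ over positive integers with $m_1+\dots+m_j=n$. Potter's bounds give $u(m)\le Cu(n)(n/m)^{2/3}$ for $1\le m\le n$. Comparing sums with Beta integrals, by induction on $j$, we get
\[
u_j(n)\le\frac{C^j}{\Gamma(j/3)}\,u(n)\,(nu(n))^{j-1}.
\]
This proves the first bound. The second follows from it, since $h\sum_{n\le k}nu(n)^3\le Chku(k)\vartheta(k)$. The same estimates dominate the series, and each $u_j(n)/(N^{j-1}u(N)^j)$ is a Riemann sum for a Dirichlet integral. This gives (2).
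\end{proof}

In particular $\bbE\cZ(I,J)\to\frac1{2\pi}\iint_{s\in I,\,t\in J,\,s<t}\mathbf v(t-s)\dd s\dd t$, by \eqref{eq:doney}. Keeping only the term $\pi\hat h$ of $\mathbf v$ gives $\mathbf e(T,\hat h)\ge\hat h\sqrt T/4$.

\subsection{The second moment}
Let $V(0):=\sigma^2$ and, for $n\ge1$,
\[
V(n):=\sum_{j\ge1}\sigma^{2j+2}\sum_{m_1+\dots+m_j=n,\ m_i\ge1}v(m_1)^2\cdots v(m_j)^2,\qquad V[\ell]:=\sum_{n=0}^\ell V(n).
\]

\begin{lemma}\label{th:V}
Assume \eqref{eq:scale}.
\begin{enumerate}
\item The measures $\vartheta(N)\sum_nV(n)\delta_{n/N}$ converge vaguely on $[0,\infty)$ to a universal measure $\bV_{\hat h}$. The measure $\bV_0$ has infinite mass.
\item For every $A$ there is $C_A$ such that, if $\hat h\sqrt t\le A$ and $\log(1/t)>C_A$, then
\[
\limsup_{\gb\searrow0}\ \max_{1\le\ell\le tN}\vartheta(\ell)V[\ell]\le\big(\log(1/t)-C_A\big)^{-1}.
\]
\item For all $T,\gep>0$ there is $\mu>0$ such that, for small $\gb$,
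\[
\sum_{n=0}^\ell V(n)e^{-\mu n/N}\le\frac\gep{\vartheta(\ell)}\qquad(1\le\ell\le TN).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $T$ and set $v(n)$ to zero for $n>TN$; this does not change $V$ on $[0,TN]$. Then
\[
\sum_nV(n)e^{-\mu n/N}=\Big(\sigma^{-2}-\sum_{1\le n\le TN}v(n)^2e^{-\mu n/N}\Big)^{-1}
\]
whenever the bracket is positive. By \eqref{eq:N}, $0\le\sigma^{-2}-D(N)\le u(N+1)^2=o(\vartheta(N))$. By Lemma~\ref{th:mean}, the terms $n\le\gep N$ contribute $O(\sqrt\gep\,\vartheta(N))$ to the difference between $D(N)$ and the last sum. So the bracket divided by $\vartheta(N)$ tends to
\[
\Psi(\mu)=\int_0^\infty\Big(\frac{\ind_{\{t\le1\}}}t-\ind_{\{t\le T\}}\mathbf v(t)^2e^{-\mu t}\Big)\dd t,
\]
which is positive for large $\mu$. Convergence of the Laplace transforms for all large $\mu$ implies vague convergence \cite[XIII.1, Th.~2a]{Feller}, and $T$ is arbitrary. If $\hat h=0$, then $v=u$ and no truncation is needed. In that case the Laplace transform of the limit is $1/(\log\mu+\gamma_E)$ for $\mu>e^{-\gamma_E}$, which is unbounded. So $\bV_0$ has infinite mass.

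(2) Summing a geometric series and using Lemma~\ref{th:mean}(1), we get $V[\ell]\le(D(N)-D(\ell)-C_A\vartheta(\ell))^{-1}$ when the bracket is positive. For fixed $\ell$, $D(N)-D(\ell)\to\infty$. For $\ell\le tN$ we have $D(N)-D(\ell)\ge D(\lfloor\ell/t\rfloor)-D(\ell)$, and this is asymptotic to $\vartheta(\ell)\log(1/t)$ as $\ell\to\infty$.

(3) By (2), we can fix a small $t$ such that $V[\ell]\le\gep/(3\vartheta(\ell))$ for $\ell\le tN$. For $tN<\ell\le TN$ we have $\vartheta(\ell)\sim\vartheta(N)$, and the sum is at most $V[\lfloor tN\rfloor]+e^{-\mu t}V[\lfloor TN\rfloor]$. By (1), $\vartheta(N)V[\lfloor TN\rfloor]$ is bounded, so it suffices to take $\mu$ large.
\end{proof}

Let $f_I(m):=\sum_{a\in NI,\,a\le m}v(m-a)$ and $g_J(n):=\sum_{b\in NJ,\,b\ge n}v(b-n)$. By \eqref{eq:chaos},
\begin{equation}\label{eq:covform}
\Cov(\cZ(I,J),\cZ(I',J'))=e^{2h}K(N)^2\sum_{m\le n}f_I(m)f_{I'}(m)\,V(n-m)\,g_J(n)g_{J'}(n).
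\end{equation}
By Lemma~\ref{th:mean}, $f_I(\lfloor sN\rfloor)/(Nu(N))$ converges, uniformly for bounded $s$, to the continuous function $\mathbf f_I(s):=\int_{I\cap(0,s)}\mathbf v(s-a)\dd a$. Similarly $g_J$ has a limit $\mathbf g_J$. Lemma~\ref{th:V}(1) and \eqref{eq:doney} show that \eqref{eq:covform} tends to
\[
\frac1{4\pi^2}\int_{[0,\infty)}\bV_{\hat h}(\mathrm dr)\int_0^\infty\mathbf f_I(s)\mathbf f_{I'}(s)\,\mathbf g_J(s+r)\mathbf g_{J'}(s+r)\dd s .
\]
This proves Proposition~\ref{th:mom}(1). For $\hat h=0$ the formula gives
\[
\mathbf s^2(T,0)=\frac2{3\pi^2}\int_{[0,T]}(1-r/T)^3\,\bV_0(\mathrm dr),
\]
which diverges as $T\to\infty$. For $\hat h=A/\sqrt T$ and $k=\lfloor TN\rfloor$, \eqref{eq:covform} and Lemma~\ref{th:mean}(1) give, for small $\gb$,
\[
\Var Y_k\le C_AK(k)^2\,k\,(ku(k))^4\,V[k]\le C_A'\,\vartheta(k)V[k].
\]
Lemma~\ref{th:V}(2) then completes the proof of Proposition~\ref{th:mom}(3).

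\subsection{The third moment}
By translation invariance and \eqref{eq:doney}, Proposition~\ref{th:mom}(2) follows from the next lemma.

\begin{lemma}
Assume \eqref{eq:scale}, fix $T$ and let $\kappa=3/20$. For integers $1\le x,y\le k\le TN$, let $S$ be the sum of $e^{-h}Z_{a,b}$ over $1\le a\le x$ and $k-y<b\le k$, with $a\le b$. There is $C=C(T,\hat h)$ such that, for small $\gb$,
\[
\bbE S^3\le C\,(xy\,u(k))^3\,\frac k{x\vee y}\Big(\frac{k^2}{xy}\Big)^\kappa .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the expansion.} By Lemma~\ref{th:mean}, $v\le Cu$ on $[0,k]$. When we sum \eqref{eq:chaos} over $a$ and $b$, the first factor becomes at most $Cx\,u(n_1+x)$ and the last one at most $Cy\,u(k+1+y-n_j)$. The constant term becomes at most $Cxy\,u(k+1+x+y)$. So, up to a factor $Cxy$, we may regard the expansion as starting at $-x$ and ending at $k+1+y$.

Expand $S^3$ using three replicas. A term has non-zero expectation only if every site that occurs is used by at least two replicas. Label each such site by the set of replicas that use it, and cut the ordered list of sites into \emph{stretches}. A site used by all three replicas is a stretch by itself, called triple. The other stretches are the maximal runs of sites labelled by the same pair. We add the triple stretches $\{-x\}$ and $\{k+1+y\}$, with indices $0$ and $m+1$.

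Let $\ell_i\ge0$ be the length of stretch $i$, let $g_i\ge1$ be the gap between stretches $i-1$ and $i$, and put $G_i:=g_i+\ell_i+g_{i+1}$. Then
\begin{equation}\label{eq:constr}
g_1\ge x,\qquad g_{m+1}\ge y,\qquad\sum_i\ell_i\le k,\qquad\sum_ig_i+\sum_i\ell_i=k+1+x+y .
\end{equation}
There are at most $4^m$ sequences of labels. Summing over the interior of a pair stretch gives $V(\ell_i)$. A triple stretch gives $|\bbE\eta_1^3|$, which is at most $\sigma^2=V(0)$ for small $\gb$.

We now collect the factors between stretches. Gap $i$ contributes one factor $u(g_i)$ for each replica common to stretches $i-1$ and $i$. The number of these is one, plus one for each of the two stretches that is triple. If stretch $i$ is a pair, the remaining replica belongs to both neighbouring stretches and contributes $u(G_i)$. If stretch $i\in\{1,\dots,m\}$ is triple, its two extra factors satisfy $u(g_i)u(g_{i+1})\le u(G_i)$, by the renewal property. Hence
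\begin{equation}\label{eq:third}
\frac{\bbE S^3}{(xy)^3}\le Cu(k)^3+\sum_{m\ge1}C^m\sum_{g,\ell}u(g_1)u(g_{m+1})\prod_{i=1}^{m+1}u(g_i)\prod_{i=1}^mV(\ell_i)u(G_i),
\end{equation}
where the inner sum is subject to \eqref{eq:constr}.

\emph{Step 2: splitting the chain.} Let $\gep>0$ and take $\mu$ from Lemma~\ref{th:V}(3), applied with $10T$. At the price of one factor $e^{\mu T}$ we may replace $V(\ell)$ by $\bar V(\ell):=V(\ell)e^{-\mu\ell/N}$. Below, $C$ does not depend on $\gep$.

By symmetry assume $y\ge x$. Adding $j\in\{0,\dots,y-1\}$ to $g_{m+1}$ changes the summand by a bounded factor. Averaging over $j$, we gain a factor $C/y$, and the total length in \eqref{eq:constr} is now only required to lie in $[k,5k]$.

Some $G_i$ is at least $k/m$, and for that index $u(G_i)\le Cm\,u(k)$. After this bound, we keep only the constraints $g_1\ge x$, $g_{m+1}\ge y$, $g_j\le5k$ and $\ell_j\le k$. The sum factorizes, and the inner sum of \eqref{eq:third} is at most
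\begin{equation}\label{eq:split}
e^{\mu T}\,\frac{Cm\,u(k)}y\,\frac\gep{\vartheta(k)}\sum_{i=1}^m\Sigma_i(x)\,\Sigma_{m+1-i}(y),
\end{equation}
where
\[
\Sigma_i(x):=\sum_{\substack{g_1\ge x,\ g_1,\dots,g_i\le5k\\ \ell_1,\dots,\ell_{i-1}\le k}}u(g_1)^2\prod_{j=1}^{i-1}\bar V(\ell_j)\,u(G_j)\,u(g_{j+1}).
\]

\emph{Step 3: a Schur test.} For $1\le G\le10k$, decompose $\ell/G$ dyadically and use Lemma~\ref{th:V}(3). Since $u/\vartheta$ has index $-1/2$,
\[
\sum_{\ell\le k}\bar V(\ell)\,u(G+\ell)\le C\gep\sum_{j\ge0}\frac{u(2^jG)}{\vartheta(2^jG)}\le C\gep\,\frac{u(G)}{\vartheta(G)}.
\]
Let $\phi(g):=u(g)^2g^\kappa$. Its index $\kappa-1$ is larger than $-1$, while the index of $\phi u/\vartheta$ is smaller than $-1$. Splitting the sum at $g=g'$ and using Karamata's theorem, we get for $g'\le5k$
\[
\sum_{g\le5k}\phi(g)\sum_{\ell\le k}\bar V(\ell)\,u(g+\ell+g')\,u(g')\le C\gep\,g'\phi(g')\,\frac{u(g')^2}{\vartheta(g')}=C\gep\,\phi(g').
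\]
Since $u(g)^2\ind_{\{g\ge x\}}\le x^{-\kappa}\phi(g)$, iterating this bound gives
\[
\Sigma_i(x)\le(C\gep)^{i-1}x^{-\kappa}\sum_{g\le5k}\phi(g)\le C(C\gep)^{i-1}\vartheta(k)\,(k/x)^\kappa .
\]
Insert this in \eqref{eq:split}. The series in \eqref{eq:third} is then at most
\[
Ce^{\mu T}\,\frac{u(k)\vartheta(k)}y\Big(\frac{k^2}{xy}\Big)^\kappa\sum_{m\ge1}m^2(C\gep)^m .
\]
The last series converges if $\gep$ is small enough, and $u(k)\vartheta(k)=ku(k)^3$. This proves the lemma.
\end{proof}

\end{document}
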